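\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\T}{\mathsf T}
\newcommand{\rl}{\mathsf Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\Y}{\mathcal Y}
\newcommand{\E}{\mathcal E}
\newcommand{\cat}{\mathscr C}
\newcommand{\Sk}{\mathscr S}
\newcommand{\uq}{\mathfrak u}
\newcommand{\nil}{\mathfrak n}
\newcommand{\TV}{\mathsf{TV}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
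\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[Turaev--Viro invariants and the Habiro ring]{Turaev--Viro invariants of flat $SL_n(\C)$-bundles and the Habiro ring of a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from the graded skein HQFT of Costantino, Geer, Ha\"ioun and Patureau-Mirand, we define numerical invariants of closed $3$-manifolds with a sufficiently non-abelian flat $SL_n(\C)$-bundle, one for each root of unity of order prime to $2n$. For an infinitesimally rigid bundle, such as that of a hyperbolic structure, we prove that these invariants, divided by the adjoint Reidemeister torsion, are the values of a single element of the Habiro ring of the trace field.
\end{abstract}

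\maketitle
\tableofcontents

\section*{Introduction}

A homotopy quantum field theory (HQFT) with group $G$ is a TQFT for manifolds that carry a flat $G$-bundle \cite{Tur10}. Costantino, Geer, Ha\"ioun and Patureau-Mirand \cite{CGHP26} built a non-compact $3$-dimensional HQFT from the skein modules of any $G$-chromatic category. Their main example comes from the unrestricted quantum group and contains the modified Turaev--Viro invariants of \cite{GPT11,GP13}. Its group is solvable, so the flat bundle of a hyperbolic structure is out of its reach. Quantum invariants that do depend on such bundles are known for links, cusped manifolds and surface diffeomorphisms, mostly in rank one \cite{BB04,KR05,BWY21,McP25,GY26}. For a closed manifold with an irreducible bundle and no link, the skein theory of \cite{FKL23,Kin24} gives a line rather than a number.

A second circle of ideas is arithmetic. After work of Murakami, Ohtsuki and Rozansky \cite{Mur94,Oht95,Roz98}, Habiro showed that the Witten--Reshetikhin--Turaev invariants of an integral homology sphere at all roots of unity are the values of one element of a completion of $\Z[q]$; see \cite{Hab08,HL16}. This theory belongs to the trivial flat connection. An analogue is expected for the other flat connections \cite{GL23}. Garoufalidis, Scholze, Wheeler and Zagier \cite{GSWZ24} defined the ring in which it should live, the Habiro ring of a number field, and produced elements of it from the gluing equations of ideal triangulations. Their motivating example is the product $\Phi(h)\Phi(-h)$, where $\Phi$ is the perturbative complex Chern--Simons series of the figure-eight knot. Topological invariance of such series at $q=1$, for cusped manifolds and $SL_2$, is proved in \cite{GSW23}. This paper joins the two subjects, for closed manifolds and in every rank.

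\subsection*{Results}
Let $G=SL_n(\C)$, let $M$ be a closed connected oriented $3$-manifold, and let $\rho:\pi_1(M)\to G$ be a representation. Roots of unity are assumed to have order prime to $2n$.

We begin with the invariants. The group $G$ acts on the category of modules over the small quantum group \cite{AG03,Bic16,DEN17}, and the crossed product is $G$-chromatic. To evaluate its non-compact HQFT on $M$, we remove a solid torus.

\begin{theorem*}[Theorem \ref{T:closed}]
If the image of $\rho$ contains an element with $n$ distinct eigenvalues, then this HQFT defines a topological invariant $\TV_\zeta(M,\rho)\in\C$ for each root of unity $\zeta$.
\end{theorem*}

There is no auxiliary link and no phase ambiguity. Our main result is that the invariants at different roots of unity come from one object. Call $\rho$ \emph{regular} if it is irreducible and $\rho([\pi_1M,\pi_1M])$ contains an element with $n$ distinct eigenvalues. Zariski dense representations are regular. Call $\rho$ \emph{rigid} if $H^1(M;\Ad\rho)=0$.

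\begin{theorem*}[Theorem \ref{T:main}]
Let $\rho$ be regular and rigid, with trace field $\KK$ and adjoint Reidemeister torsion $\tau$. There is a unique element $I(M,\rho)$ of the Habiro ring of $\KK$ whose values at the roots of unity are, compatibly with Galois conjugation,
$$I(M,\rho)(\zeta)=\TV_\zeta(M,\rho)/\tau .$$
\end{theorem*}

The theorem applies to every closed oriented hyperbolic $3$-manifold and every $n$, with $\rho$ the $n$-dimensional symmetric power of a lift of the holonomy. Indeed, a loxodromic commutator then has distinct eigenvalues, and rigidity is Raghunathan's vanishing theorem (see \cite{MP12}).

Lastly, we deduce the analogues of the theorems of Murakami, Ohtsuki and Rozansky.

\begin{theorem*}[Corollary \ref{C:series} and Theorem \ref{T:cong}]
Let $\rho$ be regular and defined over a number field, and put $\tau=0$ if $\rho$ is not rigid. For almost all primes $p$,
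$$\TV_{\zeta_p}(M,\rho)^p\equiv\tau^{p-1}\pmod{\zeta_p-1}.$$
If $\rho$ is rigid, the invariants at prime order determine a topological invariant in $\KK[[q-1]]$, integral outside finitely many primes. Together with $\tau$, it recovers them by $p$-adic summation.
\end{theorem*}

The proof writes $\TV_\zeta$ as the trace of the monodromy of an open book on a finite dimensional quotient of a tensor power of $\OO_q(G)$. The monodromy is defined over $\Z[q^{\pm1}]$, but the quotient exists only at $q=\zeta$. Near $\zeta$ the monodromy is a differential operator, and we give it a trace by a residue. This follows the holomorphic Lefschetz formula \cite{AB68,Tol73}, whose denominator here becomes the torsion. The gluing law of the Habiro ring expresses that the residue does not change when the coordinates are replaced by their $p$-th powers.

We expect the series at $q=1$ to be the symmetrized perturbative Chern--Simons series of $\rho$. We do not prove this, and we prove nothing about the growth of $\TV_\zeta$.

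\section{Preliminaries}

\subsection{Quantum matrices}\label{SS:qm}
Fix $n\ge2$ and put $r=n-1$. Let $\T\subset G$ be the diagonal torus, with coordinates $L_1,\dots,L_r$ the first diagonal entries. Let $\rl$ be the root lattice, with $(\alpha,\alpha)=2$ for roots, and let $\varrho$ be half the sum of the positive roots. For $t\in\T$ put $D(t)=\prod_\alpha(1-t^\alpha)$, the product running over all roots. For $\beta\in\rl$ let $q^\beta\in\T$ be the point where a weight $\nu$ takes the value $q^{(\beta,\nu)}$.

Let $\MM$ be the $\Z[q^{\pm1}]$-bialgebra of quantum $n\times n$ matrices \cite{PW91}. Its generators $x_{ij}$ satisfy, for $i<i'$ and $j<j'$,
\begin{gather*}
x_{ij'}x_{ij}=qx_{ij}x_{ij'},\qquad x_{i'j}x_{ij}=qx_{ij}x_{i'j},\\
[x_{ij'},x_{i'j}]=0,\qquad [x_{i'j'},x_{ij}]=(q-q^{-1})x_{ij'}x_{i'j}.
\end{gather*}
The ordered monomials form a basis. The quantum determinant is central, and $\OO=\MM/(\det_q-1)$ is a Hopf algebra, free over $\Z[q^{\pm1}]$. Its antipode lifts to the anti-endomorphism of $\MM$ given by the quantum cofactors. We grade both algebras by $\rl$, giving $x_{ij}$ the weight $\varepsilon_j-\varepsilon_i$. Each $a\in\T$ defines a character $\ev_a$.

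List the $x_{ij}$ with $i\neq j$ by decreasing $|i-j|$. The relations show that the left ideal generated by any initial segment of this list is two-sided. The whole list generates the kernel of $\OO\to\Z[q^{\pm1}][\T]$.

\subsection{Roots of unity}\label{SS:roots}
Throughout, $m$ is a positive integer prime to $2n$. Let $q=\zeta$ have order $m$. The $x_{ij}^m$ are then central. The map $x_{ij}\mapsto x_{ij}^m$ is a bialgebra map from the coordinate ring of ordinary matrices to $\MM$, which sends each minor to the $m$-th power of the quantum minor \cite[Chapter 7]{PW91}. Over $\C$, it makes $\OO$ a finitely generated projective $\C[G]$-module \cite{DL94}.

Let $H_g$ be the fiber of this module at $g\in G$. The coproduct gives maps $H_{gh}\to H_g\otimes H_h$, and $\ev_a$ is a character of $H_{a^m}$. The Hopf algebra $\uq=H_1^*$ is the small quantum group \cite{Tak92}; for $m=1$ it is $\C$. We use the following facts \cite{Lus90,Lyu95,BBG21}.
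\begin{enumerate}
\item It is $\rl$-graded, with a triangular decomposition $\uq^-\uq^0\uq^+$. Here $\uq^0$ is the group algebra of the $m$-torsion $\T[m]$, and $\uq^\pm$ has character $\prod_{\alpha>0}(1-e^{\pm m\alpha})/(1-e^{\pm\alpha})$.
\item It is ribbon, with pivot $q^{2\varrho}$. Its $R$-matrix is the factor $q^{(\cdot,\cdot)}$ on weights, times $1$ plus terms of $\uq^+\otimes\uq^-$ of nonzero weight in each factor.
\item Its projective modules carry a non-degenerate m-trace $\mathsf t$, unique up to a scalar.
\end{enumerate}

\subsection{The graded skein HQFT}\label{SS:hqft}
Consider a $G$-graded pivotal tensor category with a nonzero projective generator in each degree, a non-degenerate m-trace on its projective objects, and a finite tensor category in degree $1$. It is $G$-chromatic by \cite[Proposition 5.9 and Remark 5.10]{CGHP26} and \cite{CGPV23}.

By \cite[Theorem 6.7]{CGHP26} it defines a symmetric monoidal functor $\Sk$ on cobordisms with flat $G$-bundle in which every component has a nonempty source. The space $\Sk(\Sigma)$ is spanned by homogeneous graphs with a projective edge in each component. The holonomy along a path is the product of the degrees of the edges it crosses. Thus base points can be added or removed away from a graph without changing it. Handles act as follows.
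\begin{enumerate}
\item A $1$-handle adds its belt circle, which is turned into a skein by a chromatic map at any nearby projective edge.
\item A $2$-handle cuts the projective edge $P$ that crosses its attaching circle, and inserts bases of $\Hom(\mathbf 1,P)$ and $\Hom(P,\mathbf 1)$ dual for $\mathsf t$.
\item A $3$-handle evaluates a graph in the sphere by $\mathsf t$.
\end{enumerate}
Unless stated otherwise, a manifold with boundary is viewed as a cobordism to $\emptyset$.

\subsection{The Habiro ring}
Let $\KK$ be a number field, let $\Delta$ be a multiple of $2n$ and of its discriminant, and put $R=\OO_\KK[1/\Delta]$. Write $R[\zeta_m]=R\otimes\Z[\zeta_m]$. As in \cite{GSWZ24}, choose roots of unity with $\zeta_{mm'}=\zeta_m\zeta_{m'}$ for coprime $m,m'$ and $\zeta_{p^j}^p=\zeta_{p^{j-1}}$. For $p\nmid\Delta$, let $\Fr_p$ be the Frobenius automorphism of $R_p=R\otimes\Z_p$, extended so as to fix $\zeta_{pm}$ and $x$.

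\begin{definition}[{\cite[Definition 1.1]{GSWZ24}}]
The Habiro ring $\mathcal H_R|_{2n}$ consists of the families of series $f_m\in R[\zeta_m][[x]]$, for $m$ prime to $2n$, such that for all primes $p\nmid\Delta$,
\begin{equation}\label{E:glue}
f_m(x+\zeta_{pm}-\zeta_m)=(\Fr_pf_{pm})(x)\quad\text{in }R_p[\zeta_{pm}][[x]].
\end{equation}
The series $f_m$ is the expansion at $q=\zeta_m+x$, and $f_m(0)$ is the value at $\zeta_m$.
\end{definition}

\begin{lemma}\label{L:unique}
An element of $\mathcal H_R|_{2n}$ is determined by its values.
\end{lemma}
\begin{proof}
Suppose that all values vanish, and take $p\nmid m\Delta$. By \eqref{E:glue}, $f_m$ vanishes at $\zeta_{p^jm}-\zeta_m$ for every $j$. By Weierstrass preparation, a nonzero series over the integers of a $p$-adic field has finitely many zeros in the open unit disc.
\end{proof}

\section{An $SL_n(\C)$-chromatic category}

In this section and the next we work over $\C$, with $q=\zeta$ of order $m$.

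\subsection{The category}
Let $\cat$ be the category of families $V=(V_g)_{g\in G}$ of finite dimensional spaces with coassociative and counital maps $\delta:V_{gh}\to V_g\otimes H_h$. Tensor products and duals are taken componentwise, and $q^{2\varrho}$ gives a pivotal structure. The $H_g$ are bi-Galois objects of $H_1$, and $H_{gh}$ is the cotensor product $H_g\,\square\,H_h$ (see \cite{Bic16,DEN17}). Hence $V\mapsto V_1$ is a pivotal equivalence from $\cat$ to $\uq$-modules, with inverse $V_1\mapsto(V_1\,\square\,H_g)_g$.

The formula $(V^g)_h=V_{gh}$ defines a right action of $G$ on $\cat$ by pivotal automorphisms. Let $\cat_G$ be the crossed product. Its objects of degree $g$ are written $g\boxtimes V$, and
$$(g\boxtimes V)\otimes(h\boxtimes W)=gh\boxtimes(V^h\otimes W).$$

\begin{proposition}
The category $\cat_G$ is $G$-chromatic.
\end{proposition}
\begin{proof}
The perfect group $G$ acts on the line of m-traces of $\cat$, so it fixes $\mathsf t$. Therefore $\mathsf t_{g\boxtimes P}=\mathsf t_P$ has both partial trace properties. The hypotheses of Subsection \ref{SS:hqft} hold.
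\end{proof}

\subsection{Mapping tori}
Let $F$ be a compact connected oriented surface with nonempty boundary. On each boundary circle fix a marked point, colored by a homogeneous projective object, and a base point just to its right. Fix a flat bundle on $F$, trivialized at the base points. Let $\Sk(F)$ be the skein space of graphs that end at the marked points and define this bundle.

Cut $F$ into a disc along $k$ arcs. By excision \cite{MSWY23,RST24}, $\Sk(F)$ is the coend, over the colors of $k$ edges crossing the arcs, of the space of colors of one coupon in the disc. It is enough to use projective colors. Write $\overline F$ for the mirror image of $F$.

\begin{lemma}\label{L:pairing}
The pairing $\langle x,y\rangle=\Sk(F\times[0,1])(x\cup y)$ between $\Sk(F)$ and $\Sk(\overline F)$ is perfect.
\end{lemma}
\begin{proof}
Color the $k$ edges by projective generators $W_i$ of the appropriate degrees. The algebra $\mathsf A=\bigotimes_i\End(W_i)$ is symmetric for $\mathsf t$; let $e_j,e^j$ be dual bases. The space $V$ of colors of the coupon is an $\mathsf A$-bimodule, and
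$$\Sk(F)=V/[\mathsf A,V],\qquad\Sk(\overline F)=V^*/[\mathsf A,V^*].$$
The cobordism consists of $k$ handles of index $2$ and one of index $3$. It gives $\langle v,v^*\rangle=v^*(\sum_je_jve^j)$. So we must show that $v\mapsto\sum_je_jve^j$ is an isomorphism from $V/[\mathsf A,V]$ to the centralizer of $\mathsf A$ in $V$.

This holds for the bimodule $\mathsf A\otimes\mathsf A$, hence for projective bimodules. Now $V=\Hom_\uq(P,N_1\otimes\dots\otimes N_l)$, where $P$ is projective and the $N_j$ are twists of the $W_i$, of their duals, and of the other boundary colors. Thus $V$ is a summand of a sum of copies of $N_1\otimes\dots\otimes N_l$. A generator is projective over its endomorphism algebra, so $V$ is projective.
\end{proof}

Let $\varphi$ be a diffeomorphism of $F$ that preserves the bundle and is the identity near $\partial F$. Give its mapping torus $M_\varphi$ the bundle with trivial holonomy along the circles swept by the base points. Let $y$ be a skein in $\partial F\times[0,1]$, with the given colors at both ends and trivial holonomy along the arcs swept by the base points. It acts on $\Sk(F)$ by gluing, and it closes up to a skein $\hat y$ in $\partial M_\varphi$.

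\begin{proposition}\label{P:torus}
We have $\Sk(M_\varphi)(\hat y)=\tr(\varphi_*\circ y\mid\Sk(F))$.
\end{proposition}
\begin{proof}
Attaching a slab $F\times[-\epsilon,\epsilon]$ along $\partial F\times[-\epsilon,\epsilon]$ amounts to attaching $1$-handles and one $2$-handle inside these annuli. Suppose that each annulus meets the skein only in the projective strand through its marked point. The handle maps are local. They replace these strands by an element $\sum c'\otimes c''$ of $\Sk(F)\otimes\Sk(\overline F)$ that does not depend on the rest of the manifold.

Applied to $F\times[-1,1]$, this gives $\langle x,z\rangle=\sum\langle x,c''\rangle\langle c',z\rangle$. By Lemma \ref{L:pairing}, $\sum c'\otimes c''$ is the copairing. Applied to $M_\varphi$, it gives $\sum\langle\varphi_*yc',c''\rangle$, which is the trace.
\end{proof}

\subsection{Hopf words}\label{SS:words}
For $Q\in\cat$, $v^*\in Q_1^*$ and $v\in Q_g$, let $c(v^*,v)=(v^*\otimes\Id)\delta(v)\in H_g$. These matrix coefficients identify the coend of $Q_1^*\otimes Q_g$ with $H_g$.

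Let $F$ be a disc with $k$ bands and connected boundary. Let $\gamma_i$ be the loop that runs through the $i$-th band from its left end to its right end. A bundle is a point $\rho=(g_1,\dots,g_k)\in G^k$, where $g_i=\rho(\gamma_i)$. The diffeomorphism $\varphi$ induces $\psi:G^k\to G^k$, $\rho\mapsto\rho\circ\varphi_*$. The boundary word gives $\mu:G^k\to G$, with $\mu\psi=\mu$. We orient the boundary so that the incoming color at the marked point is $t^{-1}\boxtimes P$, where $t=\mu(\rho)$.

By the tensor product rule of $\cat_G$, the two ends of the $i$-th band contribute to the coupon a pair of objects $Q^*$, $Q^{g_i}$. Therefore
$$\Sk(F)=\Hom_\uq(P,E_\rho),\qquad E_\rho=H_{g_1}\otimes\dots\otimes H_{g_k}.$$
Here $E_\rho$ is the fiber of $E=\OO^{\otimes k}$ at $\rho$, and $\T[m]$ acts on it through the grading.

Similarly, the skeins in a cylinder from $t^{-1}\boxtimes P$ to $t^{-1}\boxtimes P'$, with trivial holonomy along the base arc, are the classes $[f]$ of morphisms $f:Q\otimes P\to P'\otimes Q^t$ of $\cat$. They form the \emph{tube category} of $t$, in which composition tensors the objects $Q$. For dual bases $e_i,e^i$ of $Q_1$ write $f(e_i\otimes p)=\sum p_i'\otimes v_i$, and put
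$$c_f(p)=\sum p_i'\otimes c(e^i,v_i)\ \in P'\otimes H_t .$$

A \emph{Hopf word} is a map $\OO^{\otimes l}\to\OO^{\otimes k}$ built from permutations, the structure maps of $\OO$, and the characters $\ev_{q^\beta}$. It is defined over $\Z[q^{\pm1}]$ and preserves weights. At $q=1$ it is dual to a map $G^k\to G^l$, its \emph{underlying map}. At $q=\zeta$ it is semilinear over that map, so it acts on fibers. Mapping class group actions by such words were studied in \cite{MV21}.

\begin{lemma}\label{L:words}
There are Hopf words $\Psi:E\to E$ and $E\otimes\OO\to E$, $e\otimes h\mapsto e\cdot h$, with underlying maps $\psi$ and $(\Id,\mu)$, such that:
\begin{enumerate}
\item for all $\zeta$ and $\rho$, the map $\varphi_*$ is induced by $\Psi:E_{\psi(\rho)}\to E_\rho$;
\item for all $\zeta$ and $\rho$, the class $[f]$ sends $\nu\in\Hom_\uq(P',E_\rho)$ to the composite of $(\nu\otimes\Id)c_f$ with $E_\rho\otimes H_t\to E_\rho$;
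\item over $\Z[q^{\pm1}]$, the second word is a right action of $\OO$ that commutes with $\Psi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a graph in $F$ with one coupon, whose loops run through the bands in any way. To put it in standard form, fuse the strands in each band and evaluate the graph in the disc.

Cups and caps in the disc are contractions, up to powers of $q^{2\varrho}$. The matrix coefficient of a tensor product is the product of the coefficients, and that of a dual is given by the antipode. Summing over bases on the segments between bands applies an iterated coproduct to the coefficient of each loop. So the result is obtained from the coefficients of the loops by a Hopf word that depends only on the drawing.

The image of the standard graph under $\varphi$ gives (1). The standard graph with one more loop along $\partial F$ gives (2), once the pivot that comes from bending the input $Q$ of $f$ is absorbed in the word.

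The identities in (3) hold on every fiber, because gluing cylinders is associative and $\varphi$ is the identity near the boundary. Since $E$ is projective over $\C[G^k]$, they hold at every $\zeta$. Since $E$ is free over $\Z[q^{\pm1}]$, they hold over that ring.
\end{proof}

\section{Invariants of closed $3$-manifolds}

\subsection{The tube algebra}
Let $t\in\T$ with $D(t)\ne0$, and let $A_t$ be the endomorphism algebra of the regular module $\uq$ in the tube category. For $y\in A_t$, let $s(y)$ be the value on $\hat y$ of the solid torus in which the closed base arc bounds a disc. By Lemma \ref{L:pairing} for the annulus, the form $s(yy')$ is non-degenerate.

For $a\in\T$ with $a^m=t$, define a representation $X_a$ of the tube category by
$$X_a(P)=P,\qquad X_a[f]=(\Id\otimes\ev_a)c_f .$$
It commutes with $\T[m]$. We also write $X_a$ for the $A_t$-module $X_a(\uq)$. Put
$$\Theta=\sum_{w,w'\in\mathfrak S_n}\operatorname{sgn}(ww')\,L^{w'\varrho-w\varrho}\,q^{-w\varrho-w'\varrho}.$$
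This acts on $X_a$, with $L=a$ and with $q^\beta$ acting as an element of $\T[m]$.

The next formula is a Plancherel formula. Its proof by a character identity is modeled on that of Voigt and Yuncken for complex quantum groups \cite{VY19}.

\begin{proposition}\label{P:planch}
For $y\in A_t$,
$$s(y)=\frac1{m^rD(t)}\sum_{a^m=t}\tr(y\Theta\mid X_a).$$
In particular $A_t$ is semisimple.
\end{proposition}
\begin{proof}
Write $y=[f]$ with $f:Q\otimes P\to P\otimes Q^t$, where $Q$ is projective and $P=\uq$. Put $\eta_a=(\Id\otimes\ev_a)\delta:Q_t\to Q_1$. Then $\eta_ah=a^\beta h\eta_a$ for $h\in\uq$ of weight $\beta$, and $b\eta_a=\eta_{ab}$ for $b\in\T[m]$.

Let $V,W$ be $\rl$-graded $\uq$-modules on which $\T[m]$ acts through the grading. Writing $\mathsf c$ for the braiding, let
$$\sigma=(\Id\otimes\mathsf c_{P,W})(\mathsf c_{V,P}^{-1}\otimes\Id):P\otimes V\otimes W\to V\otimes W\otimes P.$$
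Fix $a$, acting on $V\otimes W$ through the grading. Let $s_{V,W}$ be the trace of the operator
$$x\mapsto\eta_a\circ\ptr_L^P\big(f(x\otimes\Id_P)\sigma\big)\circ a^{-1}\quad\text{on }\Hom_\uq(V\otimes W,Q).$$
The operator is natural and $Q$ is injective, so $s_{V,W}$ is additive in $V$ and $W$ on exact sequences.

The solid torus consists of a $2$-handle, which cuts $Q$, and a $3$-handle. This gives $s(y)=s_{\C,\C}$. For trivial modules placed in degrees $m\beta$ and $m\beta'$, we get $t^{-\beta-\beta'}s(y)$.

Let $V_\lambda$ be the module induced from a highest weight vector $v_+$ of degree $\lambda\in\rl$. Let $W_{\lambda'}$ be induced from a lowest weight vector $v_-$ of degree $\lambda'$. By the tensor identity, $V_\lambda\otimes W_{\lambda'}$ is induced from the $\uq^0$-module $\C(v_+\otimes v_-)$. So the Hom space is the weight space of $Q$ of weight $\lambda+\lambda'$. The form of the $R$-matrix gives
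$$\sigma(p\otimes v_+\otimes v_-)=v_+\otimes v_-\otimes q^{\lambda'-\lambda}p ,$$
and the left partial trace inserts $q^{-2\varrho}$. We project onto the weight space by averaging over $\T[m]$, and obtain
$$s_{V_\lambda,W_{\lambda'}}=m^{-r}\sum_{a^m=t}a^{-\lambda-\lambda'}\tr\big(y\,q^{\lambda'-\lambda-2\varrho}\mid X_a\big).$$

Simple graded modules are determined by their highest degrees, so characters determine classes in the Grothendieck group. By the Weyl denominator formula, the classes
$$\sum_w\operatorname{sgn}(w)[V_{w\varrho-\varrho}]\quad\text{and}\quad\sum_{w'}\operatorname{sgn}(w')[W_{\varrho-w'\varrho}]$$
have characters $\prod_{\alpha>0}(1-e^{-m\alpha})$ and $\prod_{\alpha>0}(1-e^{m\alpha})$. They are therefore combinations of shifted trivial modules, and $s_{\cdot,\cdot}$ takes the value $D(t)s(y)$ on this pair. This proves the formula.

The formula shows that $s$ vanishes on the Jacobson radical of $A_t$. By non-degeneracy, the radical is zero.
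\end{proof}

\subsection{Filling a solid torus}
Let $K\subset M$ be a knot, with tubular neighborhood $N_K$ and exterior $M_K$. We view these as cobordisms $N_K:\overline\Sigma_K\to\emptyset$ and $M_K:\Sigma_K\to\emptyset$.

\begin{definition}
A \emph{filling vector} for $K$ is an element $x\in\Sk(\Sigma_K)$ such that
$$\Sk(\Sigma_K\times[0,1])(x\otimes y)=\Sk(N_K)(y)\quad\text{for all }y\in\Sk(\overline\Sigma_K).$$
\end{definition}

\begin{theorem}\label{T:closed}
If $\rho(K)$ has $n$ distinct eigenvalues, then $K$ has a filling vector $x$. The number
$$\TV_\zeta(M,\rho)=\Sk(M_K)(x)$$
depends only on $\zeta$, on the oriented manifold $M$, and on the conjugacy class of $\rho$.
\end{theorem}
\begin{proof}
We may assume that a longitude has holonomy $t\in\T$. Split the $X_a$ into weight spaces $X_{a,j}$ for $\T[m]$. Proposition \ref{P:planch} reads $s=\sum d_{a,j}\tr_{X_{a,j}}$ for some scalars $d_{a,j}$. Since $A_t$ is semisimple, $X_{a,j}$ is a direct sum of modules $A_te$ with $e$ idempotent. Let $x_{a,j}$ be the sum of these idempotents, and put $x_0=\sum d_{a,j}x_{a,j}$. For every endomorphism $U$ of a finite dimensional right $A_t$-module $N$, we then have
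\begin{equation}\label{E:x0}
\tr(U\circ x_0\mid N)=\frac1{m^rD(t)}\sum_{a^m=t}\tr(U\otimes\Theta\mid N\otimes_{A_t}X_a).
\end{equation}
Proposition \ref{P:torus} for the annulus gives
$$\Sk(\Sigma_K\times[0,1])(\hat x_0\otimes\hat y)=\tr(z\mapsto yzx_0\mid A_t),$$
and this is $s(y)$ by \eqref{E:x0}. The $\hat y$ span the skein module of the torus, so $\hat x_0$ is a filling vector.

Let $x,x'$ be filling vectors for knots $K,K'$, which we make disjoint by an isotopy. View the exterior $C$ of $K\cup K'$ as a cobordism from $\Sigma_K$ to $\overline\Sigma_{K'}$, and let $y$ be the image of $x$. Then
$$\Sk(M_K)(x)=\Sk(N_{K'})(y)=\Sk(\Sigma_{K'}\times[0,1])(x'\otimes y)=\Sk(C)(x\otimes x').$$
The last term is symmetric in the two knots.
\end{proof}

\begin{remark}
Removing a ball, as in \cite[Corollary 6.8]{CGHP26}, gives zero for these bundles when $m>1$. Indeed, one may also remove $N_K$ and insert $x$. A $1$-handle then moves the graph on the sphere into a disc of $\Sigma_K$, where a closed graph with a projective edge evaluates to zero.
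\end{remark}

\subsection{Open books}\label{SS:book}
Harer \cite{Har82} proved that every element of the commutator subgroup of $\pi_1(M)$ is represented by a fibered knot. So for regular $\rho$ there is an open book $(F,\varphi)$ of $M$, with connected binding, such that $t=\mu(\rho)$ has distinct eigenvalues. Here $\rho\in G^k$ is a fixed point of $\psi$. We conjugate $\rho$ so that $t\in\T$.

\begin{proposition}\label{P:book}
With this notation,
$$\TV_\zeta(M,\rho)=\frac1{m^rD(t)}\sum_{a^m=t}\tr\big(\Psi\Theta\mid E_\rho/E_\rho\cdot\ker(\ev_a)\big).$$
In particular $\TV_1(M,\rho)=1$.
\end{proposition}
\begin{proof}
Apply Proposition \ref{P:torus} and \eqref{E:x0} to $N=\Hom_\uq(\uq,E_\rho)$. The space $N\otimes_{A_t}X_a$ is the coend of $\Hom_\uq(P,E_\rho)\otimes P$ over the tube category. The morphisms of $\cat$ reduce it to $E_\rho$. By Lemma \ref{L:words}(2), the other morphisms impose exactly the relations $e\cdot h=\ev_a(h)e$. For the last claim, note that $\Theta=D(L)$ at $q=1$.
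\end{proof}

\section{Traces of differential operators}\label{S:traces}

In this section $B$ is a commutative noetherian ring, with nilradical $\nil$.

\subsection{Differential operators}
Let $\psi:A\to A'$ be a map of commutative $B$-algebras, and let $U:N\to N'$ be a $B$-linear map from an $A$-module to an $A'$-module. Put $\delta_aU=U\circ a-\psi(a)\circ U$. We call $U$ \emph{differential along $\psi$} if, for some $l$, every product of $l$ operators $\delta_a$ kills $U$. We use the following standard facts \cite[\S16.8]{EGA}.
\begin{enumerate}
\item Composites of differential operators are differential.
\item The notion depends only on $\psi$ modulo a nilpotent ideal.
\item If $A$ is finitely generated, it suffices that for each generator $a$, some power of $\delta_a$ kills $U$.
\item For an ideal $\mathfrak a$ we have $U(\mathfrak a^{j+l}N)\subset\psi(\mathfrak a)^jN'$. The operator extends uniquely to the localizations and completions to which $\psi$ extends.
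\end{enumerate}

\begin{lemma}\label{L:descent}
Let $\pi:A\to A'$ be surjective and let $N$ be a projective $A$-module. Let $\Pi:N\to N'$ be surjective, differential along $\pi$, and $A$-linear modulo $\nil$. If $U:N'\to N''$ is $B$-linear and $U\Pi$ is differential along $\psi\pi$, then $U$ is differential along $\psi$.
\end{lemma}
\begin{proof}
Write $\Pi=\Pi'+\Pi''$, with $\Pi'$ linear and surjective and $\Pi''(N)\subset\nil N'$. Suppose that $U$ is differential on $\nil^{i+1}N'$. Then $U\Pi'=U\Pi-U\Pi''$ is differential on $\nil^iN$, so $U$ is differential on $\nil^iN'$. Conclude by descending induction on $i$.
\end{proof}

\subsection{The local trace}\label{SS:local}
Fix $m$, $t\in\T(B)$ and $c\in B^d$. Let $\Lambda$ be the completion of $B[\T]$ at the ideal generated by the $L_i^m-t_i$. Put
$$\Y_0=\Lambda[[y_1-c_1,\dots,y_d-c_d]],\qquad\Y=\Y_0[\theta_1^{\pm1},\dots,\theta_r^{\pm1}].$$
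We grade $\Y$ by $\rl$, so that the degrees of the $\theta_i$ form a basis of $m\rl$. All operators below are $\Lambda$-linear and homogeneous.

The ring $\Y_0$ is complete for $\mathfrak a=(L^m-t,y-c)$. If $F_1,\dots,F_{r+d}$ generate an ideal of definition, write $\Res[h/F]\in B$ for the Grothendieck residue of $h\prod_i(dL_i/L_i)\prod_jdy_j$; see \cite[\S7]{Lip84} and \cite[Appendix A]{Con00}. It satisfies the transformation law $\Res[h/F]=\Res[h\det C/CF]$. This law reduces it to the case of monic polynomials in one variable each, where it is an iterated ordinary residue. It vanishes for $h\in(F)$, and it commutes with base change and with translations of $y$.

Let $\psi$ be a continuous graded $\Lambda$-endomorphism of $\Y$. Put
$$o=(1,\dots,1,y_1,\dots,y_d),\qquad u=\Big(\frac{\psi(\theta_1)}{\theta_1},\dots,\frac{\psi(\theta_r)}{\theta_r},\psi(y_1),\dots,\psi(y_d)\Big).$$
We assume that the $o_i-u_i$ generate an ideal of definition of $\Y_0$.

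Let $U:\Y\to\Y$ be differential along $\psi$ and of degree $0$. Encode it by the $\Y_0$-linear form $\lambda_U$ on $\Y_0[w_1,\dots,w_{r+d}]$ given by
$$\lambda_U(w^{(j,\alpha)})=\theta^{-j}U(\theta^jy^\alpha).$$
This form kills the multiples of a large power of each $w_i-u_i$. Choose $F_i\in\Y_0[w_i]$, congruent modulo nilpotents to a positive power of $w_i-u_i$, whose multiples are killed by $\lambda_U$.

\begin{definition}
The \emph{local trace} of $U$ is
$$\Tr U=\Res\Big[\lambda_U(b_1\cdots b_{r+d})\Big/F_1(o_1),\dots,F_{r+d}(o_{r+d})\Big],$$
where $b_i=(F_i(w_i)-F_i(o_i))/(w_i-o_i)$.
\end{definition}

If $F_i$ is multiplied by another choice $F_i'$, then $b_i$ is multiplied by $F_i'(o_i)$ modulo $F_i(w_i)$. So the trace does not depend on the $F_i$. It is $B$-linear and commutes with base change.

For an operator on a graded free module of finite rank, we add the traces of the diagonal entries. An operator on a finitely generated graded projective module is first extended by zero to a free module. The next proposition shows that these choices do not matter.

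\begin{proposition}\label{P:cyclic}
Let $U:N\to N'$ be differential along $\psi$, and let $V:N'\to N$ be differential along the identity, of opposite degree. Then $\Tr(VU)=\Tr(UV)$.
\end{proposition}
\begin{proof}
Taking matrix entries, we may assume $N=N'=\Y$. Then $V$ is a sum of products of operators of the following three kinds.

The first kind is multiplication by a homogeneous element. For $\theta_i$ or $y_j$, the two forms $\lambda$ differ by an insertion of the corresponding $w_i-o_i$. We have $(w_i-o_i)b_i=F_i(w_i)-F_i(o_i)$. The first term is killed by $\lambda$ and the second by the residue. A general element of $\Y_0$ is a polynomial in $y$ over $\Lambda$ plus an element of a large power of $\mathfrak a$, and for the latter both traces vanish.

The second kind multiplies $\theta^j\Y_0$ by a binomial coefficient $\binom{j_i}{l}$. It commutes with every operator of degree $0$.

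The third kind is a divided derivative in $y$. These are the coefficients of the translation $\mathsf s:y\mapsto y+\epsilon$, where $\epsilon$ is a tuple of nilpotent variables. Translation invariance of the residue gives $\Tr(\mathsf sU'\mathsf s^{-1})=\Tr U'$. Take $U'=U\mathsf s$ and compare coefficients.
\end{proof}

If $U$ is semilinear, let $\chi(U)\in B$ be the coefficient of $L^0$ in the trace of its matrix, reduced in $\Y_0/\mathfrak a=B[L]/(L^m-t)$. For $B=\C$, this is $m^{-r}$ times the sum, over $a^m=t$, of the matrix traces at $L=a$, $y=c$.

\begin{lemma}\label{L:value}
Suppose that $o-u=C\cdot(L^m-t,y-c)$, where $\det C\equiv J/(t_1\cdots t_r)$ modulo $\mathfrak a$ and $J\in B^\times$. Then $\Tr U=\chi(U)/J$ for semilinear $U$.
\end{lemma}
\begin{proof}
Take $F_i=w_i-u_i$, so that $b_i=1$, and apply the transformation law. For $0\le j<m$, the residue of $t_iL_i^{j-1}dL_i/(L_i^m-t_i)$ is $1$ if $j=0$, and $0$ otherwise.
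\end{proof}

\subsection{Invariance under Frobenius}
Suppose that a prime $p$ is nilpotent in $B$. The subring
$$\Y'=\Lambda[[y^p-c^p]][\theta^{\pm p}]\subset\Y$$
is of the same type as $\Y$, with data $(pm,t^p,c^p)$. Suppose that an endomorphism $\psi'$ of $\Y'$ agrees with $\psi$ modulo nilpotents. An operator differential along $\psi$ is then differential along $\psi'$, so it has two local traces.

\begin{proposition}\label{P:frob}
The local traces over $\Y$ and over $\Y'$ are equal.
\end{proposition}
\begin{proof}
We may assume that $U$ acts on $\Y$. This ring is free over $\Y'$ on the monomials $(\theta,y)^\kappa$ with $0\le\kappa_i<p$. Let $\pi:\Y_0\to\Y_0'$ extract the coefficient of $(y_1\cdots y_d)^{p-1}$. The diagonal entry $U_{\kappa\kappa}$ is encoded by
\begin{equation}\label{E:diag}
\lambda_{U_{\kappa\kappa}}(h)=\pi\big(o^{p-1-\kappa}\lambda_U(w^\kappa h(w^p))\big).
\end{equation}

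Let $F_i'$ be a large power of $w_i-u_i'$, where $u_i'\equiv u_i^p$ is defined by $\psi'$. We use $F_i'$ over $\Y'$ and $F_i=F_i'(w_i^p)$ over $\Y$. The two traces then have the same denominators, and
$$b_i=b_i'(w_i^p)\sum_{j=0}^{p-1}o_i^{p-1-j}w_i^j .$$
By \eqref{E:diag}, the numerator over $\Y'$ is the image under $\pi$ of the numerator over $\Y$.

It remains to see that $\Res_{\Y_0}[h/F]=\Res_{\Y_0'}[\pi(h)/F]$ for denominators in $\Y_0'$. By the transformation law, we may take these to be powers of $L^m-t$ and $y^p-c^p$. The claim is then a statement in one variable: for $0\le j<p$, the coefficient of $y^{-1}$ in $y^jg(y^p)$ is that of $y^{-1}$ in $g(y)$ if $j=p-1$, and is $0$ otherwise.
\end{proof}

\section{The unified invariant}

Fix a regular representation $\rho$ and an open book as in Subsection \ref{SS:book}.

\subsection{Coordinates and torsion}\label{SS:coord}
Let $X$ be the space of $k$-tuples of $n\times n$ matrices. We lift Hopf words to $\MM$ by using the lift of the antipode. Their underlying maps become polynomial maps with integer coefficients, in which inverses are replaced by adjugates. In this way we get $\psi:X\to X$, and $\mu$ on $X$. The lifted action has underlying map $(\Id,\mu)$, since each standard loop runs once through its own band.

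Join $i$ to $j$ when some $\rho(\gamma_l)$ has a nonzero $(i,j)$ entry. This graph is connected, because $\rho$ is irreducible. A spanning tree gives matrix entries $\theta_1,\dots,\theta_r$ that are nonzero at $\rho$ and whose weights form a basis of $\rl$. Multiplying the other entries by Laurent monomials in $\theta$ gives a tuple $v$ of coordinates of weight $0$.

The map $\mu:G^k\to G$ is a submersion at irreducible points \cite{Gol84}. Hence the following functions have independent differentials at $\rho$: the $k$ determinants, the $\mu_{ij}$ with $i\ne j$, and $\ell_i=\mu_{ii}$ for $i\le r$. Normalize them to weight $0$. Choose $y_1,\dots,y_d$ among the $v$ that complete them, together with $\theta$, to local coordinates on $X$. Then $(\theta,\ell,y)$ are local coordinates on $Y=\mu^{-1}(\T)\subset G^k$.

The map $\psi$ preserves $Y$ and $\ell$, and commutes with conjugation by $\T$. Define $o,u$ as in Subsection \ref{SS:local}. They are functions of $(\ell,y)$, and we put
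$$J=\det\frac{\partial(o-u)}{\partial(\log\ell,y)}(\rho).$$

Our convention for the torsion of an acyclic cochain complex of length three is $\tau=\det d^1/(\det d^0\det d^2)$, with the determinants taken between complements of cocycles and coboundaries. For the cellular complex of $M$ with coefficients in $\Ad\rho$, it is a topological invariant up to sign. For irreducible $\rho$, this complex is acyclic exactly when $\rho$ is rigid.

\begin{lemma}\label{L:torsion}
The representation $\rho$ is rigid if and only if $J\neq0$. In that case $\tau=\pm J/(nD(t))$.
\end{lemma}
\begin{proof}
Collapse the page onto its standard graph, and collapse a meridian disc of the binding to a point. This gives a complex simple homotopy equivalent to $M$, with one $0$-cell, the $1$-cells $\gamma_i$, the $2$-cells $\gamma_i\times[0,1]$, and one $3$-cell. By Fox calculus, its cochain complex is
$$\mathfrak g\xrightarrow{d^0}T_\rho G^k\xrightarrow{1-d\psi}T_\rho G^k\xrightarrow{d\mu}\mathfrak g ,$$
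where $d^0$ is infinitesimal conjugation.

Write $\mathfrak g=\mathfrak t\oplus\mathfrak m$, with $\mathfrak m$ the off-diagonal matrices. On $\mathfrak m$, the map $d\mu\circ d^0$ has determinant $\pm D(t)$. So $T_\rho G^k=T_\rho Y\oplus d^0\mathfrak m$, and the complex is the direct sum of
$$\mathfrak m\to d^0\mathfrak m\xrightarrow0d^0\mathfrak m\to\mathfrak m\qquad\text{and}\qquad\mathfrak t\to T_\rho Y\to T_\rho Y\to\mathfrak t .$$
The first has torsion $\pm1/D(t)$.

For the second, use the coordinates $(\log\theta,\log\ell,y)$ and the basis of simple coroots. The first map sends $\mathfrak t$ onto the $\theta$-directions, with determinant $\pm n$. The last map is the projection to the $\ell$-directions, with determinant $\pm1$. The middle map kills the $\theta$-directions, and sends the $(\ell,y)$-directions to the $(\theta,y)$-directions with determinant $\pm J$.
\end{proof}

\subsection{Hopf words near a root of unity}
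Let $\hbar=\Phi_m(q)$ be the $m$-th cyclotomic polynomial. For a tensor power $A$ of $\MM$, with generators $x_1,x_2,\dots$, let $\xi_i$ be the operator that raises by $m$ the exponent of $x_i$ in an ordered monomial. The $\xi_i$ commute. They make $A$ a free module of finite rank over the coordinate ring of tuples of matrices. Modulo $\hbar$, this is the module structure of Subsection \ref{SS:roots}.

\begin{lemma}\label{L:diff}
Let $B$ be a $\Z[q^{\pm1}]$-algebra in which $\hbar$ is nilpotent. Over $B$, every lifted Hopf word is differential along its underlying map, and semilinear modulo $\hbar$.
\end{lemma}
\begin{proof}
Semilinearity follows from Subsection \ref{SS:roots}.

Assume first that the product of $A$ is differential over $B$. Let $g\in A$ be such that multiplication by $g^m$ is $P(\xi)+V$, where $P$ is a polynomial and $V$ vanishes modulo a nilpotent ideal of $B$. Then $V$ is differential. Consider $U:B[x]\to A$, $x^j\mapsto g^j$. Along $x^m\mapsto P$, we have
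$$\delta_{x^m}(V'U)=([V',P]+V'V)U\quad\text{for every operator }V'.$$
Iterating produces products of operators $\operatorname{ad}_P^j(V)$. Such a product vanishes if it has many factors or if one $j$ is large. So $U$ is differential.

An algebra map or anti-map between tensor powers of $\MM$ is a tensor product of such maps $U$, followed by multiplication. Hence it is differential, provided it is semilinear modulo a nilpotent ideal. This covers the coproduct, the antipode and the characters. Applied to $\Id+\epsilon\partial$ with $\epsilon^2=0$, it shows that every derivation $\partial$ is differential.

It remains to show that the product $\mathsf m$ is differential modulo $\hbar^N$. We use induction on $N$, the case $N=0$ being empty. Consider the derivation $\partial_i=\hbar^{-1}[x_i^m,\cdot\,]$. Write an ordered monomial as $e=e'e''$, where $e'$ collects the generators before $x_i$. Then
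$$\xi_ie=x_i^me-\hbar V_ie,\qquad\text{where }V_ie=\partial_i(e')e''.$$
It follows that
\begin{align*}
\mathsf m(\xi_i\otimes1)-\xi_i\mathsf m&=\hbar\big(V_i\mathsf m-\mathsf m(V_i\otimes1)\big),\\
\mathsf m(1\otimes\xi_i)-\xi_i\mathsf m&=\hbar\big(V_i\mathsf m-\mathsf m(1\otimes V_i)-\mathsf m(\partial_i\otimes1)\big).
\end{align*}
If $\mathsf m$ is differential modulo $\hbar^N$, then so are $\partial_i$ and $V_i$. The right sides are then differential modulo $\hbar^{N+1}$, and therefore so is $\mathsf m$.
\end{proof}

\subsection{Frames}\label{SS:frames}
Assume now that $\rho$ has entries in a number field $\KK'$. Choose $\Delta$ divisible by $2n$ and by the discriminant, so that $\rho$ has entries in $R'=\OO_{\KK'}[1/\Delta]$. Enlarge $\Delta$ so that the following are units: the $\theta_i(\rho)$, the number $D(t)$, the Jacobian of the local coordinates on $X$, and $J$ if it is nonzero. None of this depends on $m$.

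Let $B$ be a noetherian $R'[q^{\pm1}]$-algebra in which $\Phi_m(q)$ is nilpotent. With $\Lambda$ as in Subsection \ref{SS:local}, put
$$\A=\Lambda[[v-v(\rho)]][\theta^{\pm1}],\qquad \E=\A\otimes_{B[X]}(B\otimes\MM^{\otimes k}).$$
We multiply the weights of $\A$ by $m$, so that $\E$ is a graded free module of finite rank. Consider the following operators $\nabla_s$ and functions $f_s$, listed in this order.
$$\begin{array}{lll}
\nabla_s&f_s&\\ \hline
\text{multiplication by }\det_q-1&\det-1&\text{in each of the $k$ factors}\\
\text{the lifted action of }x_{ij}&\mu_{ij}&i\ne j,\text{ by decreasing }|i-j|\\
\text{the lifted action of }x_{ii},\text{ minus }L_i&\mu_{ii}-L_i^m&i\le r
\end{array}$$
By Lemma \ref{L:diff}, the $\nabla_s$ extend to differential operators on $\E$ along the identity, linear modulo $\nil$. Likewise $\Psi\Theta$ extends to a differential operator along $\psi$.

Put $\A_s=\A/(f_1,\dots,f_s)$ and $\E_s=\E/\sum_{i\le s}\nabla_i\E$. After normalization to weight $0$, the $f_s$ and the $y_j-y_j(\rho)$ are power series variables for $\A$. So we can view $\A_{s+1}$ as a subring of $\A_s$. The last ring in the sequence is $\Y$, with $c=y(\rho)$. We denote the last module by $\overline\E$.

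\begin{definition}
A \emph{frame} on $\E_s$ is a structure of finitely generated graded projective $\A_s$-module, extending that of graded $\Lambda$-module, such that the projection $\Pi_s:\E\to\E_s$ is differential, and is linear modulo $\nil$.
\end{definition}

Before completion, that is on $B[\T]\otimes\MM^{\otimes k}$, the operator $\nabla_{s+1}$ preserves the sum of the images of $\nabla_1,\dots,\nabla_s$. This follows from Lemma \ref{L:words}(3) and Subsection \ref{SS:qm}. Suppose that $\E_s$ has a frame. For $i\le s$, the differential operator $\Pi_s\nabla_{s+1}\nabla_i$ vanishes before completion, hence on $\E$. So $\nabla_{s+1}$ acts on $\E_s$, and it is differential by Lemma \ref{L:descent}. In the same way, for any frame, $\Psi\Theta$ acts on $\overline\E$ as a differential operator along $\psi$.

\begin{proposition}\label{P:frames}
Frames exist for $B=R'[\zeta_m][x]/(x^N)$, with $q=\zeta_m+x$.
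\end{proposition}
\begin{proof}
Here $\nil=(x)$, and the rings $\A_s/\nil$ are regular. Assume that $\E_s$ has a frame, and write $\nabla=\nabla_{s+1}$ and $f=f_{s+1}$.

On $\E_s/\nil$, the function $f$ acts as $\det_q^m-1$, as $x_{ij}^m$, or as $x_{ii}^m-L_i^m$. So it is the product of $\nabla$ with an operator that commutes with $\nabla$. Since $f$ is injective on a projective module, so is $\nabla$. The cokernel $C$ is killed by $f$, and has projective dimension at most $1$ over $\A_s/\nil$. By the Auslander--Buchsbaum formula, $C$ is projective over $\A_{s+1}/\nil$.

Lift $C$ to a graded projective $\A_{s+1}$-module $\mathcal F$. Lift a section of $\E_s/\nil\to C$ to an $\A_{s+1}$-linear map $\iota:\mathcal F\to\E_s$. Write $\nabla=\nabla'+\nabla''$, where $\nabla'$ is $\A_s$-linear and $\nabla''$ vanishes modulo $\nil$. The maps
$$(\iota,\nabla),\ (\iota,\nabla'):\ \mathcal F\oplus\E_s\to\E_s$$
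are bijective modulo $\nil$. They are bijective because $\E_s$ is flat over $B$. Thus $\iota$ identifies $\mathcal F$ with $\E_{s+1}$.

Let $(\pi,\kappa)$ be the inverse of $(\iota,\nabla')$; it is $\A_{s+1}$-linear. The projection $\E_s\to\mathcal F$ along the image of $\nabla$ is
$$\Pi=\sum_{j<N}\pi(-\nabla''\kappa)^j ,$$
which is differential over $\A_{s+1}$. The cokernel of $\nabla'$ is killed by $f^N$. So for $j\ge N$ we have $\pi(f^j\E_s)=0$ and $\kappa(f^j\E_s)\subset f^{j-N}\E_s$. Also $\nabla''$ lowers the $f$-adic order by a bounded amount. Hence $\Pi$ kills $f^j\E_s$ for large $j$.

The ring $\A_s/(f^j)$ is generated by $\A_{s+1}$ and $f$, so $\Pi$ is differential along $\A_s\to\A_{s+1}$. Modulo $\nil$ it is the quotient map to $C$.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{T:main}
Let $\rho$ be regular and rigid, and let $\KK$ be the field generated by its traces. Then $\KK$ is a number field and $\tau\in\KK^\times$. For either sign of $\tau$ and for suitable $\Delta$, there is a unique $I=(I_m)\in\mathcal H_R|_{2n}$, where $R=\OO_\KK[1/\Delta]$, such that
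$$\sigma(I_m(0))=\TV_{\sigma(\zeta_m)}(M,\sigma\rho)/\sigma(\tau)$$
for all $m$ prime to $2n$ and all ring maps $\sigma:R[\zeta_m]\to\C$. Here $\sigma\rho$ is the representation with character $\sigma\circ\tr\rho$. In particular $\pm I$ is a topological invariant of $(M,\rho)$.
\end{theorem}
\begin{proof}
Uniqueness is Lemma \ref{L:unique}. A rigid character is an isolated point of a variety defined over $\Q$. So we may assume that $\rho$ has entries in a number field $\KK'$, Galois over $\KK$, and use the notation of Subsection \ref{SS:frames}.

\emph{The series.} By Lemma \ref{L:torsion}, $J$ is a unit. On $\Y$ we have $\ell=L^m$, so the hypothesis of Lemma \ref{L:value} holds. For $B=R'[\zeta_m][x]/(x^N)$, choose a frame and take the local trace of $\Psi\Theta$ on $\overline\E$.

The identity map between two frames is differential, by Lemma \ref{L:descent}. By Proposition \ref{P:cyclic}, the trace does not depend on the frame. This holds over any $B$ for which frames exist. Frames and traces are compatible with finite base change, so as $N$ varies we obtain a series $\mathsf f_m\in R'[\zeta_m][[x]]$.

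\emph{The values.} At $x=0$ the operator is semilinear. After base change along $\sigma:R'[\zeta_m]\to\C$, the fiber of $\overline\E$ at the point $\sigma\rho$ and at $L=a$ is $E_{\sigma\rho}/E_{\sigma\rho}\cdot\ker(\ev_a)$. By Proposition \ref{P:book},
\begin{equation}\label{E:chi}
\sigma\big(\chi(\Psi\Theta)/D(t)\big)=\TV_{\sigma(\zeta_m)}(M,\sigma\rho).
\end{equation}
By Lemmas \ref{L:value} and \ref{L:torsion}, the series $I_m=\pm n\mathsf f_m$ has the required value, with a sign that does not depend on $m$.

\emph{Gluing.} Let $p\nmid\Delta$. It suffices to prove \eqref{E:glue} in each finite ring
$$B=R'[\zeta_{pm}][x]/(p^j,x^N),\qquad q=\zeta_{pm}+x.$$
Both $\Phi_m(q)$ and $\Phi_{pm}(q)$ are nilpotent in $B$. The left side of \eqref{E:glue} is the local trace over $B$ for the order $m$ and the point $\rho$; write $\A,\Y$ for its rings. The right side is the local trace for the order $pm$ and the point $\Fr_p\rho$; write $\A',\Y'$ for its rings.

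In the second case the coordinates act on $B\otimes\MM^{\otimes k}$ by the $p$-th powers of the operators $\xi_i$ of the first case. Also $\Fr_p$ is the $p$-th power modulo the nilpotent element $p$. Hence the two completions agree, and $\A'$ is the subring of $\A$ given by
$$\theta\mapsto\theta^p,\qquad v\mapsto v^p,\qquad L\mapsto L .$$
The polynomials $\psi$, $\mu$ and $\det$ have integer coefficients. So modulo $p$, this inclusion commutes with $\psi$ and sends each equation $f_s$ of the second case to the $p$-th power of that of the first. By uniqueness of extensions, the module $\overline\E$ and the operator $\Psi\Theta$ are the same in both cases.

Moreover the composites $\A'\to\A\to\Y$ and $\A'\to\Y'\subset\Y$ agree modulo $p$. Thus a frame over $\Y$ restricts to a frame over $\Y'$. Proposition \ref{P:frob} now gives \eqref{E:glue}, and so $I\in\mathcal H_{R'}|_{2n}$.

\emph{Descent.} For $g\in\operatorname{Gal}(\KK'/\KK)$, the irreducible representations $g\rho$ and $\rho$ have the same character, so they are conjugate. Computing the torsion from a fixed cell complex, we get $g\tau=\tau$. Hence $gI$ and $I$ have the same values. By Lemma \ref{L:unique} they are equal, so the coefficients of $I_m$ lie in $R[\zeta_m]$.
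\end{proof}

\section{Relation with the Reidemeister torsion}

\subsection{The series at $q=1$}
Formula \eqref{E:chi} does not use rigidity. For any regular $\rho$ defined over a number field, it shows that $\TV_{\zeta_m}(M,\rho)$ is naturally an element of $R'[\zeta_m]$.

\begin{corollary}\label{C:series}
Let $\rho$ be regular and rigid. The series $\mathcal P=\tau I_1\in1+xR[[x]]$ is a topological invariant of $(M,\rho)$. For $p\nmid\Delta$ and $j\ge1$,
$$\Fr_p^j\big(\TV_{\zeta_{p^j}}(M,\rho)\big)=\frac{\Fr_p^j(\tau)}{\tau}\,\mathcal P(\zeta_{p^j}-1)\quad\text{in }R_p[\zeta_{p^j}].$$
In particular $\TV_{\zeta_{p^j}}(M,\rho)\ne0$. The series $\mathcal P$ is determined by the $\TV_{\zeta_p}(M,\rho)$ for $p$ in any infinite set of primes.
\end{corollary}
\begin{proof}
The formula is \eqref{E:glue}, applied $j$ times, and its right side is a unit. For $j=1$, reduce it in $R_p[\zeta_p]/(p)=(R/p)[x]/(x^{p-1})$ and divide by the constant term. This gives the first $p-1$ coefficients of $\mathcal P$ modulo $p$.
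\end{proof}

\subsection{The congruence}
The leading term of this formula holds without rigidity. The computation below is the one underlying the fixed point formula for the Frobenius map \cite{Ful78}.

\begin{theorem}\label{T:cong}
Let $\rho$ be regular and defined over a number field, and put $\tau=0$ if it is not rigid. For every prime $p\nmid\Delta$,
$$\TV_{\zeta_p}(M,\rho)^p\equiv\tau^{p-1}\pmod{\zeta_p-1}.$$
Thus $\rho$ is rigid if and only if $\TV_{\zeta_p}(M,\rho)$ is prime to $p$ for almost all $p$.
\end{theorem}
\begin{proof}
Take $B=R'/p$ with $q=1$, and compare the orders $1$ and $p$ as in the gluing step above. For the order $1$ we have $\overline\E=\Y$ and $\Psi\Theta=D(L)\psi$. By \eqref{E:diag}, the trace of the matrix of this operator over $\Y'$ is
$$\pi\Big(D(L)\sum_\kappa o^{p-1-\kappa}u^\kappa\Big)=\pi\Big(D(L)\prod_i(o_i-u_i)^{p-1}\Big).$$
We reduce modulo the $p$-th powers of the $L_i-t_i$ and $y_j-c_j$. The product lies in the top degree of this truncated polynomial ring, where a linear substitution acts by the $(p-1)$-st power of its determinant. So the product equals
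$$\Big(\frac J{t_1\cdots t_r}\Big)^{p-1}\prod_i(L_i-t_i)^{p-1}\prod_j(y_j-c_j)^{p-1}.$$
Taking the coefficient of $L^0$ gives $\chi(\Psi\Theta)=D(t)J^{p-1}$.

By \eqref{E:chi}, the same element is the reduction of $\Fr_p(D(t)\TV_{\zeta_p}(M,\rho))$, which is $D(t)^p\TV_{\zeta_p}(M,\rho)^p$. Finally $J/D(t)=\pm n\tau$ by Lemma \ref{L:torsion}, and $(\pm n)^{p-1}\equiv1$.
\end{proof}

\end{document}
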